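\documentclass[letterpaper,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage[margin=3cm]{geometry}
\usepackage{hyperref}
\numberwithin{equation}{section}
\allowdisplaybreaks

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{question}{Question}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\diag}{\operatorname{diag}}
\newcommand{\lev}{\operatorname{lev}}
\newcommand{\Gam}{\mathrm{Gamma}}
\newcommand{\Ups}{\Upsilon^{\mathrm{sp}}}
\newcommand{\bV}{\mathbf{V}}
\newcommand{\bW}{\mathbf{W}}
\newcommand{\bv}{\mathbf{v}}
\newcommand{\bw}{\mathbf{w}}
\newcommand{\be}{\mathbf{e}}
\newcommand{\cA}{\mathcal{A}}
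\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\ii}{\mathrm{i}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\begin{document}

\title[Loops on the twisted cylinder]{Loops on the twisted cylinder: a spectral RSK correspondence, $\beta$-ensembles and the Airy points of the KPZ equation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\cZ_t(x,y)$ be the fundamental solution of the stochastic heat equation, whose logarithm solves the KPZ equation. We prove that at every time $t>0$ the logarithms of the eigenvalues of the operator with kernel $\cZ_t(x,y)e^{-y}$ on $L^2(0,\infty)$ form exactly an Airy point process, up to an explicit affine map. The spectral weights at the origin are independent exponential variables. Hence the free fermions in the exact solution of the KPZ equation are functions of the noise, and that solution is a spectral decomposition. The proof rests on a positive temperature counterpart of the bijection $\Upsilon$ of Imamura, Mucciconi and Sasamoto, in which their loop Greene invariants are replaced by eigenvalues. The same correspondence extends the Dumitriu--Edelman Laguerre model, for every $\beta>0$, to products of arbitrarily many bidiagonal matrices.
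\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{The goal of this paper}

The Cole--Hopf solution of the KPZ equation is the logarithm of a solution of the stochastic heat equation
\begin{equation}\label{eq:SHE}
\partial_t\cZ=\tfrac12\partial_y^2\cZ+\cZ\eta,
\end{equation}
where $\eta$ is space-time white noise. Write $\cZ_t(x,y)$ for the solution started from $\delta_x$. The law of $\cZ_t(0,0)$ was found in 2010 \cite{ACQ,CLR,Dot,SS}, and Borodin and Gorin \cite{BG16} put the answer in the form
\begin{equation}\label{eq:BG}
\E\, e^{-s\cZ_t(0,0)}=\E\prod_{k\ge1}\frac{1}{1+s\,e^{\gamma\mathfrak a_k-t/24}},\qquad \gamma=(t/2)^{1/3}.
\end{equation}
Here $\mathfrak a_1>\mathfrak a_2>\cdots$ is the Airy point process, the free fermionic process that describes the edge of the GUE spectrum. In \eqref{eq:BG} these points are auxiliary. They have no visible relation to the noise $\eta$.

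Imamura, Mucciconi and Sasamoto \cite{IMS23} found a combinatorial mechanism behind such formulas. They construct a bijection $\Upsilon$ taking integer weights on a twisted cylinder to triples $(V,W;\kappa)$, where $V,W$ are tableaux with a common shape $\mu$. Greene invariants describe this shape in two ways. Its rows come from the maximal weights $I_k$ of $k$ disjoint paths along the cylinder, and its columns from the maximal weights $D_k$ of $k$ disjoint loops around it. The invariant $I_1$ matches the $q$-Whittaker measure with the periodic Schur measure, which gives the KPZ formula and leads to its half-space versions \cite{IMS26}. This matching is an equality in law between two different models.

We follow the loops instead. If the maximum over $k$ disjoint loops is replaced by a sum, the result is a coefficient of the characteristic polynomial of the transfer matrix of the cylinder. At positive temperature the counterpart of the shape is therefore a spectrum. \emph{Our goal is to build the corresponding version of $\Upsilon$, and to use it to find the Airy points of \eqref{eq:BG} inside the stochastic heat equation itself.}

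\subsection{Transfer matrices: examples and emerging questions}\label{subs:examples}

Fix $K,M,N\ge1$, and index the rows and columns of $K\times K$ matrices by \emph{sites} $0\le r<K$. Take positive weights $u_{j,r}$ and $\ell_{i,r}$ for $0\le j<M$, $0\le i<N$, $0\le r<K$. Let $U_j$ be the upper bidiagonal matrix with $(U_j)_{r,r}=u_{j,r}$ and $(U_j)_{r,r+1}=1$. Let $L_i$ be the lower bidiagonal matrix with $(L_i)_{r,r}=1$ and $(L_i)_{r,r-1}=\ell_{i,r}$. The weights $\ell_{i,0}$ do not occur in $L_i$ and will serve as boundary weights. The \emph{transfer matrix} is
\begin{equation}\label{eq:A}
A=UL,\qquad U=U_{M-1}\cdots U_0,\qquad L=L_0\cdots L_{N-1}.
\end{equation}
The entry $A_{r,r'}$ is a sum over lattice paths from $r$ to $r'$ with $M+N$ steps. Gluing the two ends of this lattice gives a cylinder. By the Lindstr\"om--Gessel--Viennot lemma, the coefficient of $s^k$ in $\det(1+sA)$ is the partition function of $k$ disjoint loops, each winding once around it.

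Suppose $M=N=1$, with independent weights $u_{0,r}\sim\Gam(b+c(K-r))$ and $\ell_{0,r}\sim\Gam(c(K-r))$. Then $A$ is conjugate to the tridiagonal matrix of Dumitriu and Edelman \cite{DE}, and its eigenvalues form the Laguerre ensemble with $\beta=2c$. The shape parameters vary linearly along the cylinder. They play the role of the powers $q^k$ attached to its layers in \cite{IMS23}.

\begin{question}
Is the law of the spectrum still explicit when there are many factors?
\end{question}

For $M=N=1$ one inverts the spectral map using moments of the spectral measure. With more factors, the eigenvalues and spectral weights are too few to recover the matrix entries.

\begin{question}
Can the spectrum be completed to a bijection with the structure of $\Upsilon$?
\end{question}

When $M$, $N$ and the shape parameters are large, $A$ is a polymer in weak disorder and approximates a kernel $\cZ_t(x,y)e^{-cy}$ on the half line. The value $c=1$ corresponds to $\beta=2$. For this value the first moments already agree:
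\begin{equation}\label{eq:firstmoment}
\E\int_0^\infty\cZ_t(x,x)e^{-x}dx=\frac1{\sqrt{2\pi t}}=\E\sum_{k\geq 1}e^{\gamma\mathfrak a_k-t/24}.
\end{equation}

\begin{question}
Are the Airy points in \eqref{eq:BG} the spectrum of this kernel?
\end{question}

\subsection{Results, ideas and tools, and applications}

We answer all three questions affirmatively, starting with the last.

\subsubsection{The spectrum of the stochastic heat equation}
Let $\cA$ be the operator on $L^2(0,\infty)$ with kernel $\cA(x,y)=\cZ_t(x,y)e^{-y}$, and let $\cA^n(x,y)$ be the kernel of its $n$-th power. The equation \eqref{eq:SHE} is solved on the whole line. Only the endpoints $x,y$ are restricted.

\begin{theorem}\label{thm:main}
Fix $t>0$. Almost surely $\cA$ is Hilbert--Schmidt and its nonzero spectrum consists of simple positive eigenvalues $\lambda_1>\lambda_2>\cdots$. Moreover:
\begin{enumerate}
\item[(i)] the points $\mathfrak a_k=\gamma^{-1}(\log\lambda_k+t/24)$ form an Airy point process;
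\item[(ii)] there are independent standard exponential variables $\kappa_1,\kappa_2,\dots$, measurable with respect to $\eta$ and independent of $(\lambda_k)$, such that almost surely
\[
\cA^n(0,0)=\sum_{k\ge1}\kappa_k\lambda_k^n\quad(n\ge1),\qquad \int_0^\infty\cA(x,x)\,dx=\sum_{k\ge1}\lambda_k .
\]
\end{enumerate}
\end{theorem}

No limit in $t$ is taken. For instance, $\log\lambda_1$ has exactly a GUE Tracy--Widom law, up to location and scale, at every finite time. The case $n=1$ of (ii) is the almost sure identity
\[
\cZ_t(0,0)=e^{-t/24}\sum_{k\geq 1}\kappa_k\,e^{\gamma\mathfrak a_k}.
\]
Averaging over the $\kappa_k$ gives \eqref{eq:BG}, which our proof does not use. We also obtain joint laws involving the diagonal of $\cZ_t$.

\begin{corollary}
Put $\lambda(x)=e^{\gamma x-t/24}$. For $s,s'\ge0$,
\[
\E\exp\Big(-s\cZ_t(0,0)-s'\int_0^\infty\cZ_t(x,x)e^{-x}dx\Big)=\det\bigg(1-\Big(1-\frac{e^{-s'\lambda}}{1+s\lambda}\Big)\mathsf K_{\mathrm{Ai}}\bigg)_{L^2(\R)},
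\]
where $\mathsf K_{\mathrm{Ai}}$ is the Airy kernel.
\end{corollary}

Indeed, by Theorem \ref{thm:main} the left side is $\E\prod_ke^{-s'\lambda_k}(1+s\lambda_k)^{-1}$.

The closest earlier realizations of the Airy points as a spectrum are the stochastic Airy operator of Ram\'irez, Rider and Vir\'ag \cite{RRV} and the stochastic Airy semigroup of Gorin and Shkolnikov \cite{GS}. They are self-adjoint and their noise does not depend on time. To our knowledge no such realization was known for \eqref{eq:SHE}.

\subsubsection{The bijection $\Ups$}
The main tool is a change of variables
\[
\Ups:(u,\ell)\longmapsto(\lambda;V,W;\kappa),
\]
constructed in Theorem \ref{thm:bijection}. Here $\lambda$ is the spectrum of $A$, the matrices $V,W$ are totally positive and record eigenvectors, and $\kappa\in\R_{>0}^K$. Once $\lambda$ is fixed, the range of $\Ups$ is a product set, and both the Jacobian and the Gamma density below split into factors depending on $V$, on $W$ and on $\kappa$. This splitting is the analog of the identity in \cite{IMS23} that writes the weight of a matrix as $\mathscr H(V)+\mathscr H(W)+|\kappa|$.

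The plan of pushing Gamma weights through a map with a simple Jacobian comes from the work on geometric RSK \cite{COSZ,OSZ}. Recovering bidiagonal factors from minors of moments is classical; versions for networks and banded matrices appear in \cite{GSV,BFM}. At zero temperature, loops on the cylinder are also used in \cite{Ding}.

\subsubsection{Matrix models for all $\beta$}

\begin{definition}[Gamma weights]\label{def:gamma}
Let $c>0$. Let $a_0>a_1>\cdots$ satisfy $a_{r+N}=a_r-c$, and let $b_0,\dots,b_{M-1}$ satisfy $a_{K-1}+b_j>0$. The \emph{Gamma weights} are the independent variables
\[
u_{j,r}\sim\Gam(a_r+b_j),\qquad \ell_{i,r}\sim\Gam(a_{r+i}-a_{K+i}),
\]
where $\Gam(s)$ has density $x^{s-1}e^{-x}/\Gamma(s)$.
\end{definition}

\begin{theorem}[Theorems \ref{thm:HO} and \ref{thm:det} in the text]
With Gamma weights, the eigenvalues of $A$ have density
\[
\frac{\mathcal F_{a_0,\dots,a_{K-1}}(\lambda)\,\mathcal G_b(\lambda)}{\prod_{r,j}\Gamma(a_r+b_j)},
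\]
where $\mathcal F$ is the Heckman--Opdam function with $\beta=2c$, and $\mathcal G_b$ depends neither on $a$ nor on $N$. For $c=1$ they form a determinantal point process with an explicit kernel.
\end{theorem}

For $c=1$ this gives banded models for the squared singular values of products of complex Ginibre matrices \cite{AIK} (take $N=1$), and for Muttalib--Borodin ensembles \cite{Che,FW} (take $M=1$ and $a_r=-r/N$).

\subsection{Outline}
Section \ref{sec:prelim} collects the standard facts we use. In Section \ref{sec:minors} we express the weights through minors of an array on the twisted cylinder. Section \ref{sec:bijection} constructs $\Ups$, and Section \ref{sec:law} computes the law of the spectrum. In Section \ref{sec:KPZ} we pass to the stochastic heat equation and prove Theorem \ref{thm:main}. Appendix \ref{app} contains a steepest descent estimate.

\section{Preliminary notions}\label{sec:prelim}

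We write $\Delta(x)=\prod_{k<l}(x_l-x_k)$. Until Section \ref{sec:KPZ}, eigenvalues are listed in increasing order.

\subsection{Totally positive matrices}
A matrix is \emph{totally positive} if all its minors are positive, and \emph{totally nonnegative} if they are nonnegative. We need two classical results; see \cite{Pin}.
\begin{itemize}
\item (Gantmacher--Krein) An invertible totally nonnegative matrix with positive entries on the first superdiagonal and subdiagonal has distinct positive eigenvalues.
\item (Fekete) A matrix is totally positive if all its minors with consecutive rows and consecutive columns are positive.
\end{itemize}
The first applies to $A$ for all positive weights.

\subsection{Heckman--Opdam functions}
For $0<\lambda_1<\dots<\lambda_K$ and $0<\mu_1<\dots<\mu_{K-1}$, write $\mu\prec\lambda$ if $\lambda_k<\mu_k<\lambda_{k+1}$ for all $k$. Set $\mathcal F_{x}(\lambda)=\lambda^{x}$ for $K=1$, and recursively
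\begin{equation}\label{eq:HO}
\mathcal F_{x_0,\dots,x_{K-1}}(\lambda)=\frac{\prod_k\lambda_k^{x_0}}{\Gamma(c)^{K-1}\Delta(\lambda)^{2c-1}}\int_{\mu\prec\lambda}\Delta(\mu)\,\frac{\prod_{k,l}|\lambda_k-\mu_l|^{c-1}}{\prod_l\mu_l^{x_0+c}}\,\mathcal F_{x_1,\dots,x_{K-1}}(\mu)\,d\mu .
\end{equation}
Up to normalization, this is the type $A$ Heckman--Opdam function \cite{BG15,Sun}. We only use the recursion. For $c=1$ the integrals can be done inside a determinant, and induction gives
\begin{equation}\label{eq:HO1}
\mathcal F_x(\lambda)=\frac{\det(\lambda_k^{x_r})}{\Delta(x)\Delta(\lambda)}.
\end{equation}
The next lemma goes back to Dixon and Anderson; see \cite{FR}.

\begin{lemma}\label{lem:DA}
Fix $\mu$. Let $u\sim\Gam(s)$ and $\kappa_1,\dots,\kappa_{K-1}\sim\Gam(c)$ be independent. The zeros $\lambda$ of $1-u/z-\sum_l\kappa_l/(z-\mu_l)$ have density
\[
\mathbf 1_{\mu\prec\lambda}\,\frac{\Delta(\lambda)\prod_k\lambda_k^{s-1}e^{-\lambda_k}\prod_{k,l}|\lambda_k-\mu_l|^{c-1}}{\Gamma(s)\Gamma(c)^{K-1}\Delta(\mu)^{2c-1}\prod_l\mu_l^{s+c-1}e^{-\mu_l}} .
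\]
\end{lemma}

\begin{proof}
Put $\mu_0=0$ and $\kappa_0=u$. Residues give $\kappa_l=-\prod_k(\mu_l-\lambda_k)/\prod_{m\ne l}(\mu_l-\mu_m)$, and these are all positive exactly when $\lambda_1>0$ and $\mu\prec\lambda$. Expansion at infinity gives $\sum_{l\geq 0}\kappa_l=\sum\lambda_k-\sum\mu_l$. By the Cauchy determinant, the Jacobian of $\lambda\mapsto\kappa$ is $\Delta(\lambda)/(\Delta(\mu)\prod_{l\ge1}\mu_l)$. Substitute these into the Gamma densities.
\end{proof}

\subsection{The stochastic heat equation and the Airy point process}
Let $p_t(x)=e^{-x^2/2t}/\sqrt{2\pi t}$. The fundamental solution of \eqref{eq:SHE} is the Wiener chaos series
\begin{equation}\label{eq:chaos}
\cZ_t(x,y)=\sum_{k\ge0}\int_{0<s_1<\dots<s_k<t}\int_{\R^k}\prod_{i=0}^kp_{s_{i+1}-s_i}(x_{i+1}-x_i)\prod_{i=1}^k\eta(ds_i,dx_i),
\end{equation}
with $(s_0,x_0)=(0,x)$ and $(s_{k+1},x_{k+1})=(t,y)$. We take its continuous version \cite{AKQ2}.

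We use the following case of \cite[Theorem 2.3]{CSZ}. Tile a space-time strip by cells of equal volume $v$ and vanishing diameter. Attach to them independent centered variables $\omega_z$ with variance one and uniformly bounded fourth moments. Consider multilinear polynomials in the $v^{1/2}\omega_z$. Suppose that their coefficients of each degree converge in $L^2$ as step functions, and that the second moments of the terms of large degree are uniformly small. Then any finite family of these polynomials converges jointly in law to the corresponding Wiener chaos series.

The Airy point process is the determinantal process on $\R$ with kernel
\[
\mathsf K_{\mathrm{Ai}}(x,y)=\int\frac{dz}{2\pi\ii}\int\frac{dw}{2\pi\ii}\,\frac{e^{w^3/3-wy}}{e^{z^3/3-zx}}\,\frac1{w-z}.
\]
Here $w$ runs upward along $1+\R_{\ge0}e^{\pm\pi\ii/3}$ and $z$ along $-1+\R_{\ge0}e^{\pm2\pi\ii/3}$. The second equality in \eqref{eq:firstmoment} is the standard formula $\int e^{\gamma x}\mathsf K_{\mathrm{Ai}}(x,x)\,dx=e^{\gamma^3/12}/(2\sqrt{\pi}\gamma^{3/2})$.

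\section{Minors on the twisted cylinder}\label{sec:minors}

In this section we attach to the weights an array $H$ and express the weights, their volume form and the Gamma density through its minors.

\subsection{The array $H$}
It is convenient to use $A_0=LU$, which is conjugate to $A$. Let $\be_0$ be the basis vector of site $0$. Define row vectors $\bw_j$ and column vectors $\bv_i$, for all $i,j\in\Z$, by
\begin{align*}
\bw_j&=\be_0^TU_{j-1}\cdots U_0\quad(0\le j<M),&\bw_{j+M}&=\bw_jA_0,\\
\bv_i&=\ell_{i,0}\,L_0\cdots L_{i-1}\be_0\quad(0\le i<N),&\bv_{i+N}&=A_0\bv_i .
\end{align*}
The array $H_{ij}=\bw_j\bv_i$ satisfies $H_{i+N,j}=H_{i,j+M}$. It is therefore a function on the \emph{twisted cylinder} $\mathscr C=\Z^2/(N,-M)\Z$.

Let $\bW_j$ be the $K\times K$ matrix with rows $\bw_j,\dots,\bw_{j+K-1}$, and $\bV_i$ the one with columns $\bv_i,\dots,\bv_{i+K-1}$. Define minors and \emph{pivots} by
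\[
\tau_r(i,j)=\det(H_{i+\alpha,j+\beta})_{0\le\alpha,\beta<r},\qquad d_r(i,j)=\frac{\tau_{r+1}(i,j)}{\tau_r(i,j)},
\]
with $\tau_0=1$ and $d_{-1}=1$. Thus $\tau_r(i,j)$ is a leading principal minor of $\bW_j\bV_i$.

\begin{lemma}\label{lem:tri}
For $0\le j\le M$ and $0\le i\le N$,
\[
\bW_j=\widetilde\bW_jU_{j-1}\cdots U_0,\qquad\bV_i=L_0\cdots L_{i-1}\widetilde\bV_i,
\]
where $\widetilde\bW_j$ is lower unitriangular and $\widetilde\bV_i$ is upper triangular with positive diagonal. Moreover, for $j<M$, $i<N$ and $0\le r<K$,
\begin{equation}\label{eq:pivots}
u_{j,r}=\frac{d_r(0,j+1)}{d_r(0,j)},\qquad\ell_{i,r}=\frac{d_r(i,0)}{d_{r-1}(i+1,0)}.
\end{equation}
Finally, the matrices with rows $(\bw_j)_{j\ge0}$ and with columns $(\bv_i)_{i\ge0}$ are totally nonnegative.
\end{lemma}

\begin{proof}
Note that $\be_0^TL=\be_0^T$. So for $j\ge0$, the vector $\bw_j$ is $\be_0^T$ times the shortest suffix of the word $\cdots LULU$ containing $j$ upper bidiagonal factors. Row $\beta$ of $\widetilde\bW_j$ is thus $\be_0^T$ times a product of $\beta$ upper factors and some lower factors. An upper factor moves the last nonzero entry of a row vector one site further, and a lower factor keeps it in place. Neither changes its value. This proves the claim on $\widetilde\bW_j$.

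Similarly, $\bv_i$ is a positive multiple of the shortest prefix of $LULU\cdots$ containing $i$ lower factors, applied to $\be_0$. This gives the claim on $\widetilde\bV_i$. For $i<N$, column $0$ of $\widetilde\bV_i$ is $\ell_{i,0}\be_0$, and column $r\ge1$ is $L_i$ times column $r-1$ of $\widetilde\bV_{i+1}$.

Now
\[
\bW_0\bV_i=(\widetilde\bW_0L_0\cdots L_{i-1})\widetilde\bV_i,\qquad \bW_j\bV_0=\widetilde\bW_j(U_{j-1}\cdots U_0\widetilde\bV_0)
\]
are products of a lower unitriangular and an upper triangular matrix. The pivots are the diagonal entries of the second factor, and \eqref{eq:pivots} follows.

The vectors $\bw_j$ count paths in a planar network that start at successive points of the boundary line $r=0$. The vectors $\bv_i$ count paths that end at successive points of that line. The last claim is the Lindstr\"om--Gessel--Viennot lemma.
\end{proof}

\subsection{Coordinates}
Consider the loop
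\[
\mathscr L=\{(i,0):1\le i\le N\}\cup\{(0,j):0\le j<M\}\subset\mathscr C,
\]
and recall that $(0,M)=(N,0)$ in $\mathscr C$. Each point of $\mathscr C$ is uniquely $(i+r,j+r)$ with $(i,j)\in\mathscr L$ and $r\in\Z$. We call $r$ its level. The level is nondecreasing in both coordinates, because $\lev(i,j)=\max_{n\in\Z}\min(i-nN,j+nM)$. Let $\mathscr B$ be the band of levels $0,\dots,K-1$. It has $(M+N)K$ points, as many as there are weights.

\begin{proposition}\label{prop:coords}
The map $(u,\ell)\mapsto H|_{\mathscr B}$ is a bijection from positive weights onto the arrays on $\mathscr B$ such that $\tau_r(i,j)>0$ for $(i,j)\in\mathscr L$ and $r\le K$. It satisfies
\begin{equation}\label{eq:vol1}
\prod\frac{du}{u}\prod\frac{d\ell}{\ell}=\frac{\prod_{\mathscr B}dH}{\prod_{(i,j)\in\mathscr L}\tau_K(i,j)}.
\end{equation}
\end{proposition}

\begin{proof}
For $r=0,1,\dots$ in turn, \eqref{eq:pivots} determines $d_r(i,0)$ for $i<N$, and then $d_r(0,j)$ for $1\le j\le M$. Each equation introduces one new pivot, with exponent one. So weights correspond bijectively to positive pivots on $\mathscr L$, and this correspondence preserves the logarithmic volume form.

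By monotonicity of the level, these pivots involve only entries in $\mathscr B$. The function $Mi+Nj$ is well defined on $\mathscr C$. The pivot $d_r(i,j)$ equals $H_{i+r,j+r}$ plus a function of entries at which this function is strictly smaller. Hence the map from $H|_{\mathscr B}$ to the pivots is triangular with unit Jacobian. It remains to note that $\prod_{r<K}d_r(i,j)=\tau_K(i,j)$.
\end{proof}

We will also describe the band by the region
\[
\mathscr R=\big([0,N+K)\times[0,K)\big)\cup\big([0,K)\times[0,M+K)\big)\subset\Z^2 ,
\]
whose image in $\mathscr C$ is $\mathscr B$. For an array on $\mathscr R$, let $\mathsf h,\mathsf h',\mathsf h''$ be its $K\times K$ blocks with corners $(0,0)$, $(N,0)$, $(0,M)$, with rows indexed by the second coordinate. For our array they equal $\bW_0\bV_0$, $\bW_0\bV_N$, $\bW_M\bV_0$. Each of the $K^2$ equations $\mathsf h'=\mathsf h''$ identifies a point with its translate by $(-N,M)$, so these equations form no cycle. Since $|\mathscr R|-K^2=|\mathscr B|$, their solutions are exactly the arrays on $\mathscr B$. Choosing one representative of each point of $\mathscr B$, we have
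\begin{equation}\label{eq:leray}
\bigwedge_{\mathscr R}dH=\pm\bigwedge_{\mathscr B}dH\wedge\bigwedge d(\mathsf h'-\mathsf h'').
\end{equation}

\subsection{The Gamma density}
The choice of parameters in Definition \ref{def:gamma} makes all minors of order less than $K$ cancel.

\begin{proposition}\label{prop:density}
We have
\begin{gather}
\prod_{j,r}u_{j,r}^{a_r+b_j}\prod_{i,r}\ell_{i,r}^{a_{r+i}-a_{K+i}}=\tau_K(N,0)^c\prod_{i=0}^{N-1}\Big(\frac{\tau_K(i+1,0)}{\tau_K(i,0)}\Big)^{a_{K+i}}\prod_{j=0}^{M-1}\Big(\frac{\tau_K(0,j+1)}{\tau_K(0,j)}\Big)^{b_j},\label{eq:powers}\\
\sum_{j,r}u_{j,r}+\sum_{i,r}\ell_{i,r}=\sum_{j=0}^{M-1}\tr(\bW_{j+1}\bW_j^{-1})+\sum_{i=0}^{N-1}H_{i0}.\label{eq:potential}
\end{gather}
\end{proposition}

\begin{proof}
By \eqref{eq:pivots}, $\prod_ru_{j,r}=\tau_K(0,j+1)/\tau_K(0,j)$, which accounts for the $b_j$. Also $\prod_ju_{j,r}=d_r(N,0)/d_r(0,0)$. We collect the remaining exponent of $d_r(i,0)$. If $i<N$, the weight $\ell_{i,r}$ contributes $a_{r+i}-a_{K+i}$. If $i>0$, the weight $\ell_{i-1,r+1}$ contributes $a_{K+i-1}-a_{r+i}$; for $r=K-1$ there is no such weight and this expression vanishes. Adding the contribution of the $u$'s, the exponent is
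\[
-a_K\ \ (i=0),\qquad a_{K+i-1}-a_{K+i}\ \ (0<i<N),\qquad c+a_{K+N-1}\ \ (i=N).
\]
It does not depend on $r$, and \eqref{eq:powers} follows.

Let $\varsigma$ denote the sum of the subdiagonal entries of a matrix. It is additive on products of lower unitriangular matrices. By Lemma \ref{lem:tri},
\[
\tr(\bW_{j+1}\bW_j^{-1})=\tr\big(U_j\widetilde\bW_j^{-1}\widetilde\bW_{j+1}\big)=\sum_ru_{j,r}+\varsigma(\widetilde\bW_{j+1})-\varsigma(\widetilde\bW_j).
\]
Since $\bW_M=\bW_0LU$, we have $\widetilde\bW_M=\widetilde\bW_0L$. Summing over $j$, the last two terms give $\varsigma(L)=\sum_i\sum_{r\ge1}\ell_{i,r}$. Finally, $H_{i0}=\ell_{i,0}$.
\end{proof}

\section{A new bijection}\label{sec:bijection}

\subsection{The bijection $\Ups$}

\begin{definition}[Spectral data]
Let $0<\lambda_1<\dots<\lambda_K$. Let $\mathcal V_N(\lambda)$ be the set of totally positive matrices $V=(V_{ki})_{1\le k\le K,\,i\in\Z}$, and $\mathcal W_M(\lambda)$ the set of totally positive matrices $W=(W_{jk})_{j\in\Z,\,1\le k\le K}$, such that
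\begin{equation}\label{eq:periodic}
V_{k,i+N}=\lambda_kV_{ki},\quad\sum_{i=0}^{N-1}V_{ki}=1,\qquad W_{j+M,k}=\lambda_kW_{jk},\quad W_{0k}=1.
\end{equation}
Let $\mathcal D$ be the set of $(\lambda;V,W;\kappa)$ with $V\in\mathcal V_N(\lambda)$, $W\in\mathcal W_M(\lambda)$ and $\kappa\in\R_{>0}^K$.
\end{definition}

We use $V_{ki}$ ($0<i<N$) and $W_{jk}$ ($0<j<M$) as coordinates, with Lebesgue measures $dV$ and $dW$. The $K\times K$ blocks starting at column $i$ and at row $j$ are denoted by $V_i$ and $W_j$, and $\Lambda=\diag(\lambda)$.

Given positive weights, write the vectors $\bv_i,\bw_j$ in an eigenbasis of $A_0$. Whenever the normalizations in \eqref{eq:periodic} are possible, this gives
\begin{equation}\label{eq:spectral}
H_{ij}=\sum_{k=1}^K\kappa_kV_{ki}W_{jk},
\end{equation}
and we set $\Ups(u,\ell)=(\lambda;V,W;\kappa)$. Summing \eqref{eq:spectral} over one period in $i$ shows that the $\kappa_k$ are spectral weights:
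\begin{equation}\label{eq:kappa}
\be_0^TA_0^n\sum_{i=0}^{N-1}\bv_i=\sum_{k=1}^K\kappa_k\lambda_k^n\qquad(n\ge0).
\end{equation}

\begin{theorem}\label{thm:bijection}
The map $\Ups$ is a bijection from a subset of $\R_{>0}^{(M+N)K}$ of full measure onto $\mathcal D$. Under it,
\begin{equation}\label{eq:vol2}
\prod\frac{du}{u}\prod\frac{d\ell}{\ell}=\mathcal J_N(\lambda,V)\,\mathcal J'_M(\lambda,W)\,d\lambda\,dV\,dW\prod_k\frac{d\kappa_k}{\kappa_k},
\end{equation}
where $\mathcal J_N$ does not depend on $M$ and $\mathcal J'_M$ does not depend on $N$. Moreover,
\begin{equation}\label{eq:split}
\prod_{j,r}u_{j,r}^{a_r+b_j}e^{-u_{j,r}}\prod_{i,r}\ell_{i,r}^{a_{r+i}-a_{K+i}}e^{-\ell_{i,r}}=\mathcal E_a(\lambda,V)\,\mathcal E'_b(\lambda,W)\prod_k\kappa_k^ce^{-\kappa_k},
\end{equation}
where
\begin{align*}
\mathcal E_a&=(\det V_N)^c\prod_{i=0}^{N-1}\Big(\frac{\det V_{i+1}}{\det V_i}\Big)^{a_{K+i}},\\
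\mathcal E'_b&=(\det W_0)^c\prod_{j=0}^{M-1}\Big(\frac{\det W_{j+1}}{\det W_j}\Big)^{b_j}e^{-\tr(W_{j+1}W_j^{-1})}.
\end{align*}
\end{theorem}

\begin{proof}
\emph{Step 1: the data are determined by $H|_{\mathscr R}$.} Suppose that $H_{ij}=\sum_kV_{ki}W_{jk}$ on $\mathscr R$, that $\mathsf h$ is invertible, and that $V,W$ satisfy the periodicity relations in \eqref{eq:periodic} with distinct $\lambda_k$. We do not assume the normalizations. Then $\mathsf h^{-1}\mathsf h'=V_0^{-1}\Lambda V_0$. This determines $\lambda$, and it determines $V_0$ up to scaling its rows. For $0\le i<N+K$, the $i$-th column of $V_0^{-1}V$ is $\mathsf h^{-1}(H_{i\beta})_{0\le\beta<K}$. So $V$ is determined up to scaling its rows. In the same way $W$ is determined up to scaling its columns. After normalization, $\kappa$ is read from $\mathsf h$.

\smallskip
\emph{Step 2: from data to weights.} Given a point of $\mathcal D$, define $H$ by \eqref{eq:spectral}. By the Cauchy--Binet formula, its minors of order at most $K$ are positive. By Proposition \ref{prop:coords}, there are unique positive weights whose array agrees with $H$ on $\mathscr B$. By Step 1, $\Ups$ takes these weights to the given point.

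\smallskip
\emph{Step 3: almost all weights are mapped into $\mathcal D$.} The eigenvalues of $A_0$ are always simple, so we can choose an eigenbasis that depends analytically on the weights. Let $V,W$ be the coordinates of the $\bv_i,\bw_j$ in this basis, not yet normalized. Every minor of $V$, $W$ or $H$ of order at most $K$ is an analytic function of the weights. None vanishes identically. Indeed, the generalized Vandermonde matrices $(\lambda_k^{i/N})$ and $(\lambda_k^{j/M})$ are totally positive, and after normalization Step 2 applies to them. Outside a null set we may therefore assume that all these minors are nonzero. We then rescale so that $W_{0k}=1$.

Call an interval $I\subset\{1,\dots,K\}$ \emph{good} if all minors of $W$ with column set $I$ have the same sign. The full interval is good. For rows with nonnegative indices this follows from Lemma \ref{lem:tri}, and shifting all row indices by $M$ multiplies a maximal minor by $\prod\lambda_k>0$.

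Suppose $[k,k']$ is good and $k<k'$. Take the last row of a minor to be $(W_{nM,l})_l=(\lambda_l^n)_l$ and let $n\to+\infty$. The term with $\lambda_{k'}^n$ dominates, so $[k,k'-1]$ is good. Taking the first row of this form with $n\to-\infty$ shows that $[k+1,k']$ is good. Hence all intervals are good. The rows $0,M,2M,\dots$ give Vandermonde determinants, so the common sign is positive. By Fekete's criterion $W$ is totally positive.

The same argument shows that $(V_{ki}/V_{k0})$ is totally positive. It remains to check that $V_{k0}>0$. By Lemma \ref{lem:tri}, $(H_{ij})_{i,j\ge0}$ is totally nonnegative. So the leading minors of the Hankel matrix
\[
(H_{\alpha N,\beta M})_{0\le\alpha,\beta<K}=\Big(\sum_kV_{k0}\lambda_k^{\alpha+\beta}\Big)_{0\le\alpha,\beta<K}
\]
are positive, and this matrix is positive definite. It is congruent to $\diag(V_{k0})$, which proves the claim. After normalizing the rows of $V$ we obtain a point of $\mathcal D$.

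\smallskip
\emph{Step 4: the Jacobian.} We ignore signs. Introduce a second vector $\lambda'$ and a $K\times K$ matrix $\Theta$. Let $V$ satisfy \eqref{eq:periodic} with $\lambda$, let $W$ satisfy it with $\lambda'$, and put $H_{ij}=(W\Theta V)_{ji}$ on $\mathscr R$. The set $\mathcal D$ lies in the locus $\lambda'=\lambda$, $\Theta=\diag(\kappa)$.

The array on $\mathscr R$ consists of the block $\mathsf h=W_0\Theta V_0$, the $N$ vectors $\mathsf h\,(V_0^{-1}V)_{\cdot,i}$ with $K\le i<N+K$, and the $M$ vectors $(WW_0^{-1})_{j,\cdot}\,\mathsf h$ with $K\le j<M+K$. Let $J_N(\lambda,V)$ be the Jacobian of $(\lambda,V)\mapsto((V_0^{-1}V)_{\cdot,i})_i$, and $J'_M(\lambda',W)$ that of $(\lambda',W)\mapsto((WW_0^{-1})_{j,\cdot})_j$. Then
\[
\bigwedge_{\mathscr R}dH=(\det\mathsf h)^{M+N}(\det V_0\det W_0)^K\,J_NJ'_M\;d\lambda\,dV\,d\lambda'\,dW\,d\Theta .
\]
Next, $\mathsf h'-\mathsf h''=W_0(\Theta\Lambda-\Lambda'\Theta)V_0$ with $\Lambda'=\diag(\lambda')$. The middle factor vanishes on $\mathcal D$, so at points of $\mathcal D$
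\[
\bigwedge d(\mathsf h'-\mathsf h'')=(\det V_0\det W_0)^K\,\Delta(\lambda)^2\bigwedge_{k\ne l}d\Theta_{kl}\wedge\bigwedge_k\kappa_k\,d(\lambda_k-\lambda_k').
\]
By \eqref{eq:leray}, on $\mathcal D$ we get
\[
\prod_{\mathscr B}dH=(\det\mathsf h)^{M+N}\,\frac{|J_NJ'_M|}{\Delta(\lambda)^2}\;d\lambda\,dV\,dW\prod_k\frac{d\kappa_k}{\kappa_k}.
\]
Now use \eqref{eq:vol1} together with
\begin{equation}\label{eq:tauK}
\tau_K(i,j)=\det V_i\,\det W_j\prod_k\kappa_k,\qquad \det\mathsf h=\tau_K(0,0).
\end{equation}
This gives \eqref{eq:vol2} with
\[
\mathcal J_N=\frac{|J_N|}{\Delta(\lambda)}\prod_{i=1}^N\frac{\det V_0}{\det V_i},\qquad\mathcal J'_M=\frac{|J'_M|}{\Delta(\lambda)}\prod_{j=0}^{M-1}\frac{\det W_0}{\det W_j}.
\]

Finally, \eqref{eq:split} follows from Proposition \ref{prop:density}. We use \eqref{eq:tauK}, the fact that $\bW_{j+1}\bW_j^{-1}=W_{j+1}W_j^{-1}$, and the case $n=0$ of \eqref{eq:kappa}.
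\end{proof}

\subsection{A worked out example}
Let $M=N=1$. Then $V_{ki}=\lambda_k^i$ and $W_{jk}=\lambda_k^j$ carry no information, and $H_{ij}=\sum_k\kappa_k\lambda_k^{i+j}$ is a Hankel array. The vector $(V_0^{-1}V)_{\cdot,K}$ lists the coefficients of $\prod_k(z-\lambda_k)$, up to sign. Hence $|J_1|=|J'_1|=\Delta(\lambda)$, and the right side of \eqref{eq:vol2} is $\prod_kd\lambda_k\,d\kappa_k/(\lambda_k\kappa_k)$. The right side of \eqref{eq:split} is
\[
\Delta(\lambda)^{2c}\prod_k\lambda_k^{a_{K-1}+b_0}e^{-\lambda_k}\prod_k\kappa_k^ce^{-\kappa_k}.
\]
We recover the Laguerre ensemble of \cite{DE}, with independent Gamma spectral weights.

\section{The law of the spectrum}\label{sec:law}

Throughout this section the weights are those of Definition \ref{def:gamma}. We write $\mathcal F_a=\mathcal F_{a_0,\dots,a_{K-1}}$ and $\Gamma_b(x)=\prod_{j<M}\Gamma(x+b_j)$.

\subsection{General $\beta$}

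\begin{theorem}\label{thm:HO}
The variables $\kappa_1,\dots,\kappa_K$ are independent $\Gam(c)$ variables, independent of $\lambda$. There is a function $\mathcal G_b\ge0$, depending only on $K$, $c$ and $b$, such that $\lambda$ has density
\begin{equation}\label{eq:HOdensity}
\frac{\mathcal F_a(\lambda)\,\mathcal G_b(\lambda)}{\prod_{r<K}\Gamma_b(a_r)} .
\end{equation}
For $M=1$ it is $\mathcal G_b(\lambda)=\Delta(\lambda)^{2c}\prod_k\lambda_k^{b_0-1}e^{-\lambda_k}$.
\end{theorem}

\begin{proof}
The first claim is immediate from Theorem \ref{thm:bijection}. Integrating out $V$, $W$ and $\kappa$ shows that $\lambda$ has density $F_a(\lambda)G_b(\lambda)/\prod_r\Gamma_b(a_r)$, where
\[
F_a=\frac{\Gamma(c)^K}{\prod_{i,r}\Gamma(a_{r+i}-a_{K+i})}\int_{\mathcal V_N(\lambda)}\mathcal E_a\,\mathcal J_N\,dV,\qquad G_b=\int_{\mathcal W_M(\lambda)}\mathcal E'_b\,\mathcal J'_M\,dW.
\]
The function $F_a$ does not depend on $(M,b)$, and $G_b$ does not depend on $(N,a)$. So we can identify $F_a$ by taking $M=1$.

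Let $M=1$. We prove \eqref{eq:HOdensity}, with the stated $\mathcal G_b$, by induction on $K$. The case $K=1$ is clear. The weights at sites $r\ge1$ are Gamma weights for size $K-1$ and the sequence $(a_{r+1})_{r\ge0}$. Denote the associated objects by a superscript $-$, and the eigenvalues by $\mu$. Then
\[
L=\begin{pmatrix}1&0\\\bv&L^-\end{pmatrix},\qquad U=\begin{pmatrix}u_{0,0}&\bw^-_0\\0&U^-\end{pmatrix},\qquad\bv=\sum_{i<N}\bv_i^-.
\]
The formula for $\bv$ comes from splitting a path according to the step at which it moves from site $1$ to site $0$. Thus $LU$ is the sum of $0\oplus A_0^-$ and the rank one matrix $\binom{1}{\bv}(u_{0,0},\bw_0^-)$. By \eqref{eq:kappa},
\[
\frac{\det(z-A_0)}{z\det(z-A_0^-)}=1-\frac{u_{0,0}}z-\sum_{l=1}^{K-1}\frac{\kappa_l^-}{z-\mu_l}.
\]
Given $\mu$, the $\kappa_l^-$ are independent $\Gam(c)$ variables, and $u_{0,0}$ is an independent $\Gam(a_0+b_0)$ variable. Multiply the density in Lemma \ref{lem:DA} by the density of $\mu$ and integrate over $\mu$. The result is the recursion \eqref{eq:HO}, which completes the induction.

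Any two sequences $a$ admit a common value of $b_0$. The case $M=1$ therefore shows that $F_a/\mathcal F_a$ is one and the same function of $\lambda$ for all $N$ and $a$. For general $M$, let $\mathcal G_b$ be $G_b$ times this function.
\end{proof}

\begin{corollary}[Cauchy identity]\label{cor:cauchy}
If $x_0>\dots>x_{K-1}>\max(x_0-c,-\min_jb_j)$, then
\[
\int\mathcal F_x(\lambda)\,\mathcal G_b(\lambda)\,d\lambda=\prod_{r<K}\Gamma_b(x_r).
\]
\end{corollary}

\begin{proof}
Take $N=K$ and $a_r=x_r$ for $r<K$ in Theorem \ref{thm:HO}.
\end{proof}

\subsection{The case $\beta=2$}

\begin{theorem}\label{thm:det}
Let $c=1$ and $\chi(z)=\prod_{r<K}(z-a_r)$. The points $\log\lambda_k$ form a determinantal process with kernel
\begin{equation}\label{eq:kernel}
\mathsf K(y,y')=\oint\frac{dz}{2\pi\ii}\int\frac{dw}{2\pi\ii}\,\frac{\Gamma_b(w)\chi(w)}{\Gamma_b(z)\chi(z)}\,\frac{e^{zy-wy'}}{w-z}.
\end{equation}
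Here $z$ goes counterclockwise around $a_0,\dots,a_{K-1}$, and $w$ goes up a vertical line to the right of the $z$ contour.
\end{theorem}

\begin{proof}
Put $y_k=\log\lambda_k$, and let $\nu$ be the image in the variables $y$ of the measure $\Delta(y)\Delta(\lambda)^{-1}\mathcal G_b(\lambda)\,d\lambda$. By \eqref{eq:HO1} and Corollary \ref{cor:cauchy},
\begin{equation}\label{eq:HC}
\int_{y_1<\dots<y_K}\frac{\det(e^{x_ry_k})}{\Delta(x)\Delta(y)}\,\nu(dy)=\prod_r\Gamma_b(x_r)
\end{equation}
for $x$ in a nonempty open set. Let
\[
\phi(y)=\frac1{2\pi\ii}\int\Gamma_b(w)e^{-wy}\,dw,\qquad\Re w>-\min_jb_j .
\]
This function and all its derivatives are $O(e^{-\sigma y})$ on $\R$ for every $\sigma>-\min_jb_j$, and $\int e^{xy}\phi(y)\,dy=\Gamma_b(x)$. By Andr\'eief's identity, the signed measure
\[
\nu'(dy)=\Delta(y)\det\big((-\partial)^r\phi(y_k)\big)_{0\le r<K,\,1\le k\le K}\,dy
\]
also satisfies \eqref{eq:HC}, with absolute convergence.

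By the Harish-Chandra--Itzykson--Zuber formula, the left side of \eqref{eq:HC} is a constant times the Laplace transform of the conjugation invariant measure on Hermitian matrices with radial part $\nu$. A Laplace transform on an open set determines the measure, so $\nu=\nu'$. Hence the density of $y$ is proportional to
\[
\det(e^{a_ry_k})\,\det\big((-\partial)^r\phi(y_k)\big).
\]
This is a biorthogonal ensemble, and we find its kernel in the usual way; compare \cite{CKW}. The functions
\[
\psi_r(y)=\int\frac{dw}{2\pi\ii}\,\frac{\Gamma_b(w)\chi(w)\,e^{-wy}}{\Gamma_b(a_r)\chi'(a_r)(w-a_r)}
\]
lie in the span of $\phi,\dots,\phi^{(K-1)}$ and satisfy $\int e^{a_sy}\psi_r(y)\,dy=\delta_{rs}$. So the kernel is $\sum_re^{a_ry}\psi_r(y')$, which is the sum of the residues in $z$ of \eqref{eq:kernel}.
\end{proof}

\section{The KPZ equation}\label{sec:KPZ}

We now let the transfer matrix converge to $\cA$. In this section eigenvalues are listed in decreasing order, and $C$ denotes constants that may depend on $t$.

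\subsection{Setup}
Let $\theta\to\infty$ through the integers, and take
\[
c=1,\qquad M=N=\lfloor2t\theta^2\rfloor,\qquad K=N\theta,\qquad a_r=\theta-\lfloor r/N\rfloor,\qquad b_j=0.
\]
The weights are then
\begin{equation}\label{eq:shapes}
u_{j,r}\sim\Gam(\theta-\lfloor r/N\rfloor),\qquad\ell_{i,r}\sim\Gam(\theta-\lfloor(r+i)/N\rfloor),
\end{equation}
where $\Gam(0)$ means $0$.

This sequence $a$ is only weakly decreasing. It is the limit as $\varepsilon\downarrow0$ of the admissible sequences $a_r-\varepsilon(r\bmod N)$. Along this limit the weights converge in law and the kernel \eqref{eq:kernel} converges locally uniformly. So Theorem \ref{thm:det} remains valid. So does the description of the joint law of $\lambda$ and the left sides of \eqref{eq:kappa} given by Theorem \ref{thm:HO}.

Add to $A$ the column $A_{\cdot,-1}=U\sum_{i<N}\bv_i$. It counts paths that end at a site $-1$, which they reach using one of the weights $\ell_{i,0}$. For $x,y\ge0$ put
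\[
r=\lfloor\theta x\rfloor,\qquad r'=\lceil\theta y\rceil-1,\qquad\cA_\theta(x,y)=\theta\,(4\theta)^{-N}\theta^{r'-r}A_{r,r'},
\]
with $\cA_\theta=0$ if $r\ge K$ or $r'\ge K$. Note that $y=0$ corresponds to $r'=-1$.

The operator $\cA_\theta$ on $L^2(0,\infty)$ has nonzero eigenvalues $\lambda_k^\theta=(4\theta)^{-N}\lambda_k(A)$, and $\int\cA_\theta(x,x)\,dx=\sum_k\lambda_k^\theta$. The left side of \eqref{eq:kappa} equals $\be_0^TA^{n-1}A_{\cdot,-1}$ for $n\geq1$. Therefore
\begin{equation}\label{eq:discretelaw}
\Big(\lambda^\theta,\big(\cA_\theta^n(0,0)\big)_{n\ge1}\Big)\overset{d}{=}\Big(\lambda^\theta,\Big(\sum_k\kappa_k(\lambda_k^\theta)^n\Big)_{n\ge1}\Big),
\end{equation}
where $(\kappa_k)$ is an independent sequence of independent standard exponential variables.

\begin{proposition}\label{prop:airy}
The point process $\{\gamma^{-1}(\log\lambda_k^\theta+t/24)\}_k$ converges in law, in the vague topology, to the Airy point process.
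\end{proposition}

The proof is in Appendix \ref{app}.

\subsection{Convergence of the operator}
Consider on $[0,\infty)^2$ the measure
\[
\mathfrak m=(\delta_0+dx)\otimes(\delta_0+dy)+(1+y^2)\,\delta_y(dx)\,dy,
\]
and let $\mathcal H=L^2(\mathfrak m)$. Convergence of kernels in $\mathcal H$ implies Hilbert--Schmidt convergence on $L^2(0,\infty)$. It also implies convergence of the integral along the diagonal, and of the value at $(0,0)$ of each power of the kernel.

\begin{proposition}\label{prop:conv}
The kernel $\cA_\theta$ converges in law to $\cA$ in $\mathcal H$.
\end{proposition}

\begin{proof}
A path from $r$ to $r'$ has $2N$ steps. Each step has two options, and the one leading to the smaller site carries a Gamma weight. The path collects $N+r-r'$ such weights in total. Let $\mathbb W$ be the measure giving mass $\theta4^{-N}$ to each path in $\Z$ from $r$ to $r'$. Its total mass is
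\[
p^\theta(x,y)=\theta P_{2N}(r'+N-r)\le C,
\]
where $P_n$ is the binomial distribution with parameters $n$ and $1/2$.

Put independent $\Gam(\theta)$ variables $G$ on all weighted edges, at all sites of $\Z$, and set $\cZ^\theta(x,y)=\mathbb W[\prod G/\theta]$. This is the strict-weak polymer of \cite{CSS,OO}. A $\Gam(\alpha)$ variable with $0\le\alpha\le\theta$ is the product of a $\Gam(\theta)$ variable and an independent $\mathrm{Beta}(\alpha,\theta-\alpha)$ variable. So we may write
\[
\cA_\theta(x,y)=\mathbb W\Big[\Pi\prod G/\theta\Big].
\]
Here $\Pi\in[0,1]$ is the product of the Beta variables along the path, and $\Pi=0$ if the path visits a site $\ge K$. The Beta variables are independent of the $G$'s.

\smallskip
\emph{Step 1: the homogeneous polymer.} We follow the method of \cite{AKQ1,CSZ}. Write $G/\theta=1+\omega/\sqrt\theta$. The $\omega$'s are centered, with variance one and bounded fourth moments. Add $(n-N)^+$ to the position after step $n$, so that all increments lie in $\{0,1\}$. In $\cZ^\theta$, the coefficient of $\omega_{n_1,r_1}\cdots\omega_{n_k,r_k}$, with $n_1<\dots<n_k$, is
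\begin{equation}\label{eq:coeff}
\theta\,(4\theta)^{-k/2}\prod_{i=0}^kP_{n_{i+1}-n_i-1}(r_{i+1}-r_i),
\end{equation}
where $(n_0,r_0)=(0,r)$ and $(n_{k+1},r_{k+1})=(2N+1,r'+N)$.

Let $\sigma_k(x,y)$ be the sum of the squares of these coefficients. Bound one copy of each factor by $\max P_{n-1}\le Cn^{-1/2}$. The sum of the other copies over $r_1,\dots,r_k$ is at most $2^kP_{2N}(r'+N-r)$. The sum over the $n_i$ is bounded by a Dirichlet integral, and we obtain
\begin{equation}\label{eq:sigma}
\sigma_k(x,y)\le\frac{C^{k+1}}{\Gamma((k+1)/2)}\,p^\theta(x,y).
\end{equation}
For fixed $k$, the same estimate bounds the terms in which some gap $n_{i+1}-n_i$ is below $\varepsilon\theta^2$ by $O(\sqrt\varepsilon)\,p^\theta(x,y)$.

Place $\omega_{n,r}$ at the space-time point $(n/4\theta^2,(r-n/2)/\theta)$. The cells have volume $v=1/(4\theta^3)$. Where all gaps are at least $\varepsilon\theta^2$, the local central limit theorem shows that $v^{-k/2}$ times \eqref{eq:coeff} converges in $L^2$ to the $k$-th kernel in \eqref{eq:chaos}. Combined with the bound on small gaps, this gives convergence of the kernels in $L^2$ with respect to the space-time variables and the measure $e^{-2y}\mathfrak m(dx,dy)$.

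By \eqref{eq:sigma} and the result of \cite{CSZ} recalled in Section \ref{sec:prelim}, all finite dimensional projections of $e^{-y}\cZ^\theta\in\mathcal H$ converge in law to those of $\cA$. The convergence of the kernels and \eqref{eq:sigma} also show that these projections approximate $e^{-y}\cZ^\theta$ in mean square, uniformly for large $\theta$. Hence $e^{-y}\cZ^\theta\to\cA$ in law in $\mathcal H$. In particular $\cA\in\mathcal H$ almost surely.

\smallskip
\emph{Step 2: the factor $e^{-y}$.} Let $O$ be the number of weighted edges shared by two paths. By \eqref{eq:sigma},
\[
\mathbb W^{\otimes2}\big[(1+3/\theta)^O\big]=\sum_k3^k\sigma_k\le Cp^\theta .
\]
We have $\E(G/\theta)^2=1+1/\theta$ and $|\Pi-e^{-y}|\le1$. The Cauchy--Schwarz inequality then gives
\begin{equation}\label{eq:compare}
\E\big(\cA_\theta-e^{-y}\cZ^\theta\big)^2\le\mathbb W^{\otimes2}\big[(1+1/\theta)^O\,\E|\Pi-e^{-y}|\big]\le Cp^\theta\,\big(\mathbb W\big[\E|\Pi-e^{-y}|^2\big]\big)^{1/2}.
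\end{equation}
Let $\mathbb P^y$ be the law of the last $N$ steps, generated backward from $r'$ by fair coin tosses. Since $\theta\max P_N\le C$, we have $\mathbb W\le C\,\mathbb P^y$ on nonnegative functions of these steps. Let $\Pi_L$ be the product of the Beta variables that they use. The largest site of the path is its midpoint, and $\Pi=\Pi_L$ if the midpoint is less than $N$.

Suppose the path jumps with the weight $\ell_{i,s}$ and then stays in place during $n$ of the remaining steps. Then $s+i=N+r'-n$. By \eqref{eq:shapes}, the shape of this weight is smaller than $\theta$ exactly when $n\le r'$. Let $\nu$ be the number of such jumps. It is the number of jumps met backward before the $(r'+1)$-th stay.

Fix $y$. With $\mathbb P^y$-probability tending to one, the midpoint is less than $N$. In that case $-\log\Pi_L$ is a sum of $\nu$ independent exponential variables of mean $1/(\theta-1)$. Also $\nu/\theta\to y$ in probability. Hence $\Pi_L\to e^{-y}$ in probability, and the last factor in \eqref{eq:compare} tends to $0$, uniformly in $x$.

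For domination, note that $\Pi\le\Pi_L$ and that $\nu$ is at least the number of jumps among the last $\min(r'+1,N)$ steps. So the mean of $\Pi_L$ under $\mathbb P^y$ is at most $e^{-\min(y,N/\theta)/2}$. Moreover $\Pi=0$ for $y>N$, and $N/\theta\ge\sqrt N/C$. The last factor in \eqref{eq:compare} is therefore at most $Ce^{-\sqrt y/C}$. Since $p^\theta\le C$ and $\int p^\theta(x,y)\,dx\le C$, dominated convergence gives $\E\|\cA_\theta-e^{-y}\cZ^\theta\|_{\mathcal H}^2\to0$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:main}}
By Proposition \ref{prop:conv} and Skorokhod's theorem, we may assume that $\cA_\theta\to\cA$ in $\mathcal H$ almost surely. The regularized determinant $\det_2(1-s\cA)$ is entire in $s$ and continuous in the Hilbert--Schmidt norm, locally uniformly in $s$. Its zeros are the inverses of the nonzero eigenvalues, counted with algebraic multiplicity \cite[Chapter 9]{Sim}.

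By Hurwitz's theorem, the nonzero eigenvalues of $\cA$ are therefore positive, and the point process of the $\log\lambda_k^\theta$ converges vaguely to that of their logarithms. Proposition \ref{prop:airy} identifies the limit. This proves (i). It also shows that there are infinitely many eigenvalues, that they are simple, and that $\lambda_k^\theta\to\lambda_k$ for each $k$.

By \eqref{eq:discretelaw},
\[
\E\sum_k\lambda_k^\theta=\E\,\cA_\theta(0,0)\le p^\theta(0,0)\longrightarrow\frac1{\sqrt{2\pi t}}.
\]
By (i) and \eqref{eq:firstmoment}, this limit equals $\E\sum_k\lambda_k$. Fatou's and Scheff\'e's lemmas give $\E\sum_k|\lambda_k^\theta-\lambda_k|\to0$, where $\lambda_k^\theta=0$ for $k>K$. In particular
\[
\int_0^\infty\cA(x,x)\,dx=\lim_{\theta\to\infty}\sum_k\lambda_k^\theta=\sum_k\lambda_k .
\]
We can also pass to the limit on both sides of \eqref{eq:discretelaw}:
\[
\Big(\lambda,\big(\cA^n(0,0)\big)_{n\ge1}\Big)\overset{d}{=}\Big(\lambda,\Big(\sum_k\kappa_k\lambda_k^n\Big)_{n\ge1}\Big).
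\]
On the right side the $\kappa_k$ are measurable functions of $\lambda$ and the sums $m_n=\sum_k\kappa_k\lambda_k^n$, since
\[
\kappa_k=\lim_{n\to\infty}\lambda_k^{-n}\Big(m_n-\sum_{l<k}\kappa_l\lambda_l^n\Big).
\]
Applying the same functions to the left side defines the $\kappa_k$ in terms of $\eta$, and proves (ii). \qed

\subsection{Extensions}
We mention two problems that we do not solve here. For $c\ne1$, Theorem \ref{thm:HO} suggests that the spectrum of $\cZ_t(x,y)e^{-cy}$ interpolates between the $\mathrm{Airy}_{\beta}$ process of \cite{RRV}, with $\beta=2c$, as $t\to0$, and the Airy point process as $t\to\infty$. Also, Theorem \ref{thm:main} concerns a single time. The points $\mathfrak a_k(t)$ are now defined for all $t$ from one realization of $\eta$, and their joint law at different times is unknown.

\appendix

\section{Proof of Proposition \ref{prop:airy}}\label{app}

By Theorem \ref{thm:det}, the points $\log\lambda_k^\theta$ are determinantal with kernel
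\[
\oint\frac{dz}{2\pi\ii}\int\frac{dw}{2\pi\ii}\,e^{Nf(w)-Nf(z)}\,\frac{e^{zy-wy'}}{w-z},\qquad e^{f(w)}=(4\theta)^{-w}\,\Gamma(w)\prod_{k=1}^\theta(w-k).
\]
The $z$ contour encloses $1,\dots,\theta$. Put $w_c=2\theta+\frac12$ and multiply the kernel by $e^{-w_c(y-y')}$, which does not change the process. It suffices to show that the result converges, locally uniformly in $y,y'$, to
\begin{equation}\label{eq:limitkernel}
\gamma^{-1}\,\mathsf K_{\mathrm{Ai}}\Big(\frac{y+t/24}\gamma,\frac{y'+t/24}\gamma\Big).
\end{equation}

\emph{Near $w_c$.} Let $\psi=\Gamma'/\Gamma$. Then $f'(w)=2\psi(w)-\psi(w-\theta)-\log4\theta$. Using $\psi(x+\frac12)=\log x+\frac1{24x^2}+O(x^{-4})$, we find for $|\sigma|\le\theta/2$ that
\begin{equation}\label{eq:taylor}
N\big(f(w_c+\sigma)-f(w_c)\big)=\frac{\gamma^3\sigma^3}3-\frac{t\sigma}{24}+O\Big(\frac{1+|\sigma|^4}\theta\Big).
\end{equation}
Fix a small $\varepsilon>0$. Near $w_c$, take the contours
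\[
w=w_c+1+se^{\pm\pi\ii/3},\qquad z=w_c-1+se^{\pm2\pi\ii/3},\qquad0\le s\le\varepsilon\theta .
\]
By \eqref{eq:taylor}, the integrand on these segments is bounded by $C\exp(-(|w-w_c|^3+|z-w_c|^3)/C)$. By dominated convergence their contribution tends to \eqref{eq:limitkernel}.

\emph{Away from $w_c$.} Continue the $w$ contour vertically to infinity. Continue the $z$ contour vertically, away from the real axis, until it meets the circle $|z-\theta|=\theta$. Then follow this circle to the point $0$. By symmetry we consider only the upper half plane. Let
\[
h(\zeta)=2\zeta\log\zeta-(\zeta-1)\log(\zeta-1)-\zeta(1+\log4),\qquad h'(\zeta)=\log\frac{\zeta^2}{4(\zeta-1)}.
\]
Apply Stirling's formula to $\Gamma(w)$ and compare $\sum_k\log|w-k|$ with an integral. On the $w$ contour this gives
\[
\Re\big(f(w)-f(w_c)\big)=\theta\,\Re\big(h(w/\theta)-h(2)\big)+O(\log(\theta+|w|)).
\]
The same expression is a lower bound on the $z$ contour, including near $0$, where $|\Gamma|$ is large.

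We have $h'(2)=h''(2)=0$ and $h'''(2)=1/2$. So at the end of the first segment $\Re h$ is below $h(2)$, and at the end of the second it is above $h(2)$, by a fixed amount. The identity
\[
\frac{\zeta^2}{\zeta-1}=(\zeta-1)+2+\frac1{\zeta-1}
\]
shows that $\Im h'$ is positive for $|\zeta-1|>1$ and negative for $|\zeta-1|<1$. Hence $\Re h$ decreases along the vertical part of the $w$ contour, at an asymptotically linear rate. It increases along the vertical part of the $z$ contour. On the circle $\zeta=1+e^{\ii\varphi}$,
\[
\frac{d}{d\varphi}\Re h=-\sin\varphi\,\log\cos^2(\varphi/2)>0\qquad(0<\varphi<\pi),
\]
so $\Re h$ keeps increasing there. Since $|w-z|\ge1$, and the factors involving $y,y'$ are $e^{O(\theta)}$, the part of the integral in which $w$ or $z$ lies outside the initial segments is $O(e^{-\theta^3/C})$. \qed

\end{document}
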